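\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\ori}{or}

\title[Vanishing of integral Steinberg homology]{An almost linear vanishing range for the integral Steinberg homology of symplectic and special linear groups}
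\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $n$, the homology of $\Sp_{2n}(\Z)$ with coefficients in its Steinberg module vanishes integrally in all degrees $i\le n/(\log n)^{10}$, and that the same holds for $\SL_n(\Z)$. The range is optimal up to the logarithmic factor. The proof extends Gunnells' theorem on integral apartment classes from generators to higher syzygies.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be the standard symplectic form on $\Z^{2n}$, and let $T_n^\omega$ be the poset of nonzero isotropic subspaces of $\Q^{2n}$. Let $T_n$ be the poset of nonzero proper subspaces of $\Q^n$. By the Solomon--Tits theorem, each of these buildings has a single nonzero reduced homology group. These are the \emph{Steinberg modules}
\[
\St_n^\omega=\tilde H_{n-1}(T_n^\omega;\Z)\qquad\text{and}\qquad \St_n=\tilde H_{n-2}(T_n;\Z).
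\]
Borel--Serre \cite{BS} identified them as the dualizing modules of $\Sp_{2n}(\Z)$ and $\SL_n(\Z)$, whose virtual cohomological dimensions are $\nu=n^2$ and $\nu=\binom n2$. For either group $\Gamma$ we therefore have $H^{\nu-i}(\Gamma;\Q)\cong H_i(\Gamma;\St)\otimes\Q$.

Church--Farb--Putman \cite{CFP} conjectured that this vector space is zero for $\SL_n(\Z)$ if $i<n-1$. Br\"uck--Patzt--Sroka \cite{BPS} and Br\"uck--Santos Rego--Sroka \cite{BSRS} asked whether it is zero for $\Sp_{2n}(\Z)$ if $i<n$. Our main result gives vanishing in a range of size $n^{1-o(1)}$ for both groups, without inverting any prime.

\begin{theorem}\label{thm:main}
There is an $n_0$ such that for all $n\ge n_0$ and all $i\le n/(\log n)^{10}$,
\[
H_i(\Sp_{2n}(\Z);\St_n^\omega)=0\qquad\text{and}\qquad H_i(\SL_n(\Z);\St_n)=0.
\]
\end{theorem}

For an abelian group $A$, the Farrell cohomology of $\Gamma$ sits in an exact sequence
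\[
H_i(\Gamma;\St\otimes A)\to H^{\nu-i}(\Gamma;A)\to \widehat H^{\nu-i}(\Gamma;A)\to H_{i-1}(\Gamma;\St\otimes A),
\]
and it is zero for $A=\mathbb F_p$ if $\Gamma$ has no element of order $p$ \cite[Chapter X]{Brown}. Together with the universal coefficient theorem, this has the following consequence.

\begin{corollary}\label{cor:farrell}
In the range of Theorem~\ref{thm:main}, the map $H^{\nu-i}(\Gamma;A)\to\widehat H^{\nu-i}(\Gamma;A)$ is an isomorphism for both groups and every $A$. In particular,
\[
H^{n^2-i}(\Sp_{2n}(\Z);\mathbb F_p)=0\ \text{ if } p>2n+1,\qquad H^{\binom n2-i}(\SL_n(\Z);\mathbb F_p)=0\ \text{ if } p>n+1.
\]
\end{corollary}

For $\Sp_{2n}(\Z)$, rational vanishing in degree $i=0$ follows from work of Gunnells \cite{Gun} (see \cite{BSRS}), and degree $i=1$ is the main theorem of \cite{BPS}. We know of no published result in any degree $i\ge2$; see \cite{PP} for a recent discussion. For $\SL_n(\Z)$, rational vanishing in degrees $0$, $1$ and $2$ was shown in \cite{LS,CP,BMPSW}, and Deng \cite{Deng} has recently given a proof of the full conjecture of \cite{CFP}. His argument uses automorphic forms and does not see torsion. Results that include torsion were obtained in degrees at most $2$ by Lee--Szczarba \cite{LS}, Miller--Nagpal--Patzt \cite{MNP} and Miller--Patzt--Putman \cite{MPP}.

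No range can be better than linear. Indeed, $H_n(\Sp_{2n}(\Z);\St_n^\omega)\ne0$ by \cite{vdG}, and $H_{n-1}(\SL_n(\Z);\St_n)\neq0$ for large $n$ by \cite{BCGP}. We do not reach a linear range. The constant $n_0$ is effective but very large, and we have not optimized the exponent $10$.

Theorem~\ref{thm:main} comes from a statement about the Steinberg module itself. A \emph{hyperbolic pair} consists of two rank one summands of $\Z^{2n}$ whose generators have pairing $\pm1$. It determines an apartment class in the plane that it spans. Multiplying by such classes gives a chain complex
\begin{equation}\label{eq:K}
\cdots\to\bigoplus_{\{P_1,P_2\}}\St^\omega\big((P_1\cup P_2)^\perp\big)\to\bigoplus_{P_1}\St^\omega(P_1^\perp)\to\St_n^\omega\to0,
\end{equation}
whose term of degree $p$ is indexed by the sets of $p$ mutually orthogonal hyperbolic pairs (see Lemma~\ref{lem:core}). Gunnells' theorem says that integral apartment classes generate $\St_n^\omega$. By induction on $n$, this amounts to exactness of \eqref{eq:K} in degree $0$ for all $n\geq1$.

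\begin{theorem}\label{thm:exact}
For large $n$, the complex \eqref{eq:K} is exact in all degrees $p\le n/(\log n)^{10}$. So is its analogue for $\St_n$.
\end{theorem}

The closest earlier results in the symplectic case are the geometric proof of Gunnells' theorem by Br\"uck--Sroka \cite{BrS}, which is our starting point, and the presentation of $\St_n^\omega$ in \cite{BPS}. A projective resolution of a different kind was constructed by Pal \cite{Pal}. In the linear case, Theorem~\ref{thm:exact} bears on Rognes' conjecture \cite{Rog} that the common basis complex $\CB_n(\Z)$ is $(2n-4)$-connected. That conjecture is open for $\Z$, and Br\"uck--Miller--Piterman \cite{BMP} have disproved it for several other Euclidean rings.

\begin{corollary}\label{cor:rognes}
There is a $c>0$ such that $\tilde H_j(\CB_n(\Z);\Z)=0$ for all large $n$ and all $j\le n+cn/(\log n)^{10}$.
\end{corollary}

The papers \cite{BrS,BPS} enlarge a complex of isotropic lines by an explicit list of types of simplices. We use no such list. We study the flag complex $\cR$ in which two lines are adjacent whenever their pairing is $0$ or $\pm1$. An exact sequence of Meshulam \cite{Mes} reduces its connectivity to finding common neighbours of certain families of slightly more than $2n$ lines. Fewer than $2n$ lines have a common neighbour by linear algebra. Beyond that, we use Minkowski's convex body theorem. The main work is to arrange that only families with small Pfaffians occur.

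\textbf{Outline.} Section~\ref{sec:lattices} sets up a language that covers both families of groups and constructs the complex \eqref{eq:K}. Section~\ref{sec:tools} contains two lemmas on flag complexes and a form of Minkowski's theorem. Section~\ref{sec:R} proves that $\cR$ is highly acyclic. Section~\ref{sec:final} deduces the results stated above.

\section{Lattices and hyperbolic pairs}\label{sec:lattices}

In this section we attach three simplicial complexes $\cI\subseteq\cP\subseteq\cR$ to a lattice and relate them to Steinberg modules. Our inductions pass to orthogonal complements, so we have to allow forms that are not unimodular.

\begin{notation}
Simplicial complexes contain the empty simplex, and their homology has integer coefficients. We write $\eta(X)$ for the supremum of the integers $c$ such that $\tilde H_j(X)=0$ for all $j\le c-2$. Thus $\eta(X)\ge0$ always, and $\eta(X)=\infty$ if $X$ is a cone. Logarithms are natural.
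\end{notation}

A \emph{lattice} of \emph{genus} $n$ is a free abelian group $M$ of rank $2n$ with a nondegenerate alternating form $\omega\colon M\times M\to\Z$. Its dual lattice is $M^\vee\subset M_\Q$. For a finite family $B$ in $M_\Q$, let $\pf(B)\geq 0$ be the square root of the determinant of its Gram matrix. Put $\pf(M)=\pf(B)$ for a basis $B$ of $M$. We treat two settings at once.

\begin{itemize}
\item In the \emph{symplectic setting}, a \emph{line} is a rank one summand of $M$. The group $\Gamma(M)$ consists of the isometries $g$ of $M_\Q$ with $(g-1)M^\vee\subseteq M$.
\item In the \emph{linear setting}, $M=M^+\oplus M^-$ comes with a decomposition into isotropic summands. Lines are required to lie in $M^+$ or in $M^-$. Elements of $\Gamma(M)$ are required in addition to preserve both summands and to have determinant $1$ on $M^+$.
\end{itemize}

If $\pf(M)=1$, then $\Gamma(M)$ is $\Sp_{2n}(\Z)$ or $\SL_n(\Z)$, respectively. We use the same letter for a line and for a generator of it, so $|\omega(v,w)|$ is defined for lines $v,w$. They form a \emph{hyperbolic pair} if this number is $1$. For a set $C$ of lines, $C^\perp$ is its orthogonal complement in $M$. In the linear setting it inherits a decomposition.

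\begin{definition}
The \emph{core} of a set $S$ of lines consists of those $v\in S$ that are not orthogonal to all of $S$. The following complexes have the lines of $M$ as vertices. A finite set $S$ of lines is a simplex of
\begin{itemize}
\item $\cI(M)$ if its core is empty;
\item $\cP(M)$ if its core is a union of mutually orthogonal hyperbolic pairs;
\item $\cR(M)$ if $|\omega(v,w)|\le1$ for all $v,w\in S$.
\end{itemize}
We use the same definitions for $C^\perp$ when $\omega$ is degenerate on it. In that case all three complexes are cones, with a line in the radical as cone point.
\end{definition}

\begin{lemma}\label{lem:St}
If $M$ has genus $n$, then the reduced homology of $\cI(M)$ is concentrated in degree $n-1$. The group $\St(M):=\tilde H_{n-1}(\cI(M))$ is equivariantly isomorphic to $\St^\omega_n$ in the symplectic setting and to $\St_n$ in the linear setting.
\end{lemma}

\begin{proof}
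For $n=0$ we have $\St(M)=\Z$, which is the usual convention. Let $n\geq1$. Taking spans maps the poset of nonempty simplices to the poset of nonzero isotropic subspaces spanned by lines. This is a homotopy equivalence by Quillen's fibre lemma \cite{Qui}, because the lines in such a subspace span a full simplex. In the symplectic setting the target is $T^\omega_n$.

In the linear setting, send $U^+\oplus U^-$ to the interval $[U^+,(U^-)^\perp\cap M_\Q^+]$ in the poset of all subspaces of $M^+_\Q$. This identifies the target with the poset of all intervals other than $[0,M_\Q^+]$, ordered by reverse inclusion. The intervals of a poset subdivide its order complex \cite{Wal}. Omitting $[0,M^+_\Q]$ removes the open star of the edge $\{0,M^+_\Q\}$, and what remains is the suspension of $T_n$.
\end{proof}

If $M=L\oplus N$ is an orthogonal sum, the join of cycles gives an associative and equivariant product $*\colon\St(L)\otimes\St(N)\to\St(M)$. An apartment corresponds to a join of $n$ copies of $S^0$, so this is the usual concatenation of apartment classes.

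\begin{lemma}\label{lem:perp}
Let $M$ have genus $n$, and let $C$ be a simplex of $\cR(M)$ such that $N=C^\perp$ is nondegenerate, of genus $n-r$. Then $2r\le|C|$ and $\pf(N)\le(2r)^{r/2}\pf(M)$. Moreover, $\Gamma(N)$ is the subgroup of $\Gamma(M)$ that fixes the span of $C$ pointwise.
\end{lemma}

\begin{proof}
Choose $2r$ elements of $C$ that form a basis of its span, and let $L$ be the lattice they generate. Hadamard's inequality gives $\pf(L)\le(2r)^{r/2}$. Orthogonal projection embeds $M/(L\oplus N)$ in $L^\vee/L$, which has order $\pf(L)^2$. Hence
\[
\pf(L)\pf(N)=[M:L\oplus N]\pf(M)\le\pf(L)^2\pf(M).
\]
Since $N$ is a summand of $M$, the orthogonal projection of $M^\vee$ to $N_\Q$ is $N^\vee$. An isometry $g$ that fixes $L$ therefore has $(g-1)M^\vee=(g-1)N^\vee\subset N_\Q$. This proves the last statement.
\end{proof}

If $C$ is a union of $p$ mutually orthogonal hyperbolic pairs, then it spans a unimodular summand. So $C^\perp$ has genus $n-p$ and $\pf(C^\perp)=\pf(M)$. Let $\ori(C)\cong\Z$ be the orientation module of the simplex $C$. Summing over all such $C$, we put
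\[
K_p(M)=\bigoplus_C\ori(C)\otimes\St(C^\perp).
\]
In particular $K_0(M)=\St(M)$. The next lemma extends the decomposition along $\sigma$ edges in \cite[Section 5]{BrS}.

\begin{lemma}\label{lem:core}
Let $M$ have genus $n$.
\begin{enumerate}
\item We have $\eta(\cP(M))\ge n$ and $\eta(\cR(M))\ge n$.
\item The groups $K_p(M)$ form a chain complex with $H_p(K_\bullet(M))\cong\tilde H_{n-1+p}(\cP(M))$. Its differential is the sum, over the pairs $\{v,w\}\subseteq C$, of the maps that remove the oriented edge $(v,w)$ from $C$ and send $x\in\St(C^\perp)$ to $([w]-[v])*x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter the augmented chain complex by the size of the core. The simplices with core $C$ are the sets $C\sqcup I$ with $I\in\cI(C^\perp)$, and deleting a vertex of $C$ makes the core smaller. So the associated graded complex is the sum over all cores $C$ of the augmented chain complexes of $\cI(C^\perp)$, shifted up by $|C|$ and tensored with $\ori(C)$.

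Such a summand is acyclic if $C^\perp$ is degenerate. Otherwise, with $r$ as in Lemma~\ref{lem:perp}, its homology lies in degree $|C|+n-r-1\ge n-1$. This proves (1). For $\cP(M)$, a core with $p$ pairs contributes in degree $n-1+p$. The spectral sequence thus has one row, which is the complex described in (2).
\end{proof}

\section{Flag complexes and Minkowski's theorem}\label{sec:tools}

This section collects the tools for the connectivity argument. For a graph $G$, we write $\eta(G)$ for $\eta$ of its flag complex. The \emph{link} of an edge is the induced subgraph on the common neighbours of its endpoints. The first lemma is due to Meshulam \cite{Mes}. Its recursive use is familiar from the study of independence complexes, see \cite{ABZ}.

\begin{lemma}\label{lem:edges}
Let $G'$ be obtained from $G$ by adding a well-ordered set of edges. For each new edge $\epsilon$, let $G_\epsilon$ be its link at the moment when it is added. If $\eta(G')\ge c$ and $\eta(G_\epsilon)\ge c-1$ for all $\epsilon$, then $\eta(G)\ge c$.
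\end{lemma}

\begin{proof}
Adding $\epsilon$ creates the simplices $\epsilon\sqcup\tau$, where $\tau$ is a clique of $G_\epsilon$. The relative homology of this step in degree $j$ is $\tilde H_{j-2}$ of the flag complex of $G_\epsilon$, which is zero for $j\le c-1$. By transfinite induction, the relative homology of the flag complexes of $G'$ and $G$ vanishes in these degrees. Now use the long exact sequence.
\end{proof}

\begin{lemma}\label{lem:vertices}
Let $A$ be a set of vertices of $G$. For a finite clique $\sigma$ disjoint from $A$, possibly empty, let $G_\sigma$ be the induced subgraph on the vertices in $A$ that are adjacent to all of $\sigma$. If $\eta(G_\sigma)\ge c-|\sigma|$ for all $\sigma$, then $\eta(G)\ge c$.
\end{lemma}

\begin{proof}
Filter the augmented chain complex by the number of vertices outside $A$. The associated graded complex is the sum of the augmented chain complexes of the $G_\sigma$, shifted up by $|\sigma|$.
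\end{proof}

A \emph{system} is a finite family $\cS$ of lines of $M$, each with a \emph{width} $c(s)>0$. A \emph{solution} is a line $w$ with $|\omega(s,w)|<c(s)$ for all $s\in\cS$. Since $\omega$ is integral, width $1$ means orthogonality. We write $\hat s=s/c(s)$, and $\hat B=(\hat s)_{s\in B}$ for a subfamily $B$.

\begin{lemma}\label{lem:minkowski}
Let $M$ have genus $n$. A system $\cS$ has a solution if $|\cS|<2n$, and then even one that is orthogonal to $\cS$. It also has a solution if $|\cS|\geq2n$ and
\[
(2n)^{|\cS|-2n}\,\pf(M)\,\pf(\hat B)<1
\]
for every subfamily $B$ with $2n$ members.
\end{lemma}

\begin{proof}
It suffices to find a nonzero vector $w\in M$ that satisfies the inequalities. Indeed, we may divide $w$ by an integer, and in the linear setting we may first replace it by a nonzero component $w^\pm$. If $\cS$ does not span $M_\Q$, we take $w\in\cS^\perp$.

Otherwise choose $B$ with $\pf(\hat B)$ maximal, and normalize volume so that $M$ has covolume $1$. The open parallelepiped $\{w:|\omega(\hat s,w)|<1\text{ for }s\in B\}$ has volume $2^{2n}/(\pf(M)\pf(\hat B))$. By maximality and Cramer's rule, every other $\hat s$ is a combination of $\hat B$ with coefficients in $[-1,1]$. So $|\omega(\hat s,\cdot)|<2n$ on the parallelepiped.

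By Brunn's theorem, the volume of the parallel sections of a symmetric convex body does not increase as they move away from the origin. Imposing one further inequality $|\omega(\hat s,\cdot)|<1$ therefore divides the volume by at most $2n$. After imposing all of them, the volume is still greater than $2^{2n}$, and Minkowski's theorem applies.
\end{proof}

\section{Connectivity of the complex $\cR$}\label{sec:R}

This section proves the following theorem, on which all our results rest.

\begin{theorem}\label{thm:R}
Let $n$ be sufficiently large. If $M$ has genus $n$ and $\log\pf(M)\le 3n/(\log n)^3$, then $\eta(\cR(M))\ge n+d$ for all integers $1\leq d\le3n/(\log n)^{10}$.
\end{theorem}

Each time we pass to a link in Lemma~\ref{lem:edges}, we gain one degree and add two lines to a system whose solutions are vertices of the link. For most of the argument, we add edges in such a way that the Gram matrix of these lines has a triangular structure and an inverse of small norm. The bound on the inverse is what later allows us to add about $2d$ lines beyond the first $2n$.

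\begin{notation}
Fix $M$ and $d$ as in the theorem, and put
\[
\lambda=\log n,\qquad m_0=\Big\lfloor\frac n{100\lambda^3}\Big\rfloor,\qquad k=\Big\lceil\frac n{\lambda^{13/2}}\Big\rceil,\qquad\delta=\lambda^{-9/4}.
\]
Define integers by $W_0=2$ and $W_{j+1}=\lceil(1+\delta)W_j\rceil$. Let $J$ be minimal with $W_J\ge n^2$, and put $\Lambda=W_J$. Then $\Lambda\le2n^2$ and $J=O(\lambda^{13/4})$. Here and below, implied constants are absolute. These choices ensure that
\begin{equation}\label{eq:errors}
\delta n,\qquad Jk\lambda,\qquad dn\lambda/k,\qquad\log\pf(M)\qquad\text{are all }o(n/\lambda^2).
\end{equation}
\end{notation}

\subsection{Positions}
A \emph{position} consists of a graph $G$ whose vertices are lines of $M$, lines $v_1,e_1,\dots,v_t,e_t$, a \emph{stage} $j\le J$, integers $0=t_0\le\dots\le t_j\le t$, and for every $h\le j$ a width function $c_h$ on the $2t$ lines. We write
\begin{itemize}
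\item $\Omega_h$ for the set of solutions of $v_1,e_1,\dots,v_t,e_t$ with widths $c_h$;
\item $A_h\supseteq\Omega_h$ for the set of solutions of the first $t_h$ pairs with widths $c_h$.
\end{itemize}
We only consider positions that arise from the following recursion.

The initial position has $t=j=0$, and $G$ is the $1$-skeleton of $\cR(M)$. A position is \emph{terminal} if $j=J$ or $t=n-m_0$. In a position that is not terminal, define widths $c'\le c_j$ by
\[
c'(v_l)=1\ \text{ for all }l,\qquad c'(e_l)=1\ \text{ for }l>t-k,\qquad c'(e_l)=c_j(e_l)\ \text{ for }l\le t-k.
\]
Let $A'\subseteq\Omega_j$ be the set of solutions for $c'$. It consists of vertices of $G$, by Lemma~\ref{lem:positions} below. Add to $G$, in any well-order, all missing edges $\{v,e\}\subseteq A'$ with $|\omega(v,e)|<W_{j+1}$, and call the result $G'$. The position has two kinds of successors.

\begin{itemize}
\item \emph{A new stage.} The graph is $G'$ and the stage is $j+1$, with $t_{j+1}=t$ and $c_{j+1}=c'$. Thus $A_{j+1}=A'$.
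\item \emph{A new pair}, one for each added edge $\epsilon=\{v_{t+1},e_{t+1}\}$. The graph is the link $G_\epsilon$ of Lemma~\ref{lem:edges}. The stage is still $j$, and $c_h(v_{t+1})=c_h(e_{t+1})=W_h$ for all $h\le j$.
\end{itemize}

Note that $A_0$ is the set of all lines and that $A_0\supseteq A_1\supseteq\dots\supseteq A_j$. Let $j(l)$ be the stage at which the $l$-th pair was created, and put $R_l=|\omega(v_l,e_l)|$.

\begin{lemma}\label{lem:positions}
Every position has the following properties, for all $h\le j$.
\begin{enumerate}
\item All lines in $\Omega_h$ are vertices of $G$. Two distinct vertices $w,w'\in A_h$ with $|\omega(w,w')|<W_h$ are adjacent.
\item We have $|\omega|\le\Lambda$ on every edge of $G$, between any vertex and any $v_l$ or $e_l$, and between any two of the lines $v_l,e_l$.
\item $W_{j(l)}\le R_l\le(1+\delta)W_{j(l)}$.
\item If $l<l'$, then $\omega(v_l,v_{l'})=\omega(v_l,e_{l'})=0$. If $l<l'\le l+k$, then also $\omega(e_l,v_{l'})=0$.
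\item For $l>t_h$ we have $c_h(v_l)=c_h(e_l)=W_h$. For $l\le t_h$ we have $c_h(v_l)=1$ and $c_h(e_l)=W_{j(l)}$, except that $c_h(e_l)=1$ for at most $hk$ values of $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction along the recursion. The initial position has these properties, and a new stage preserves them by construction.

Consider a new pair $\{v,e\}\subseteq A'$. It was not an edge of $G$, so (1) gives $|\omega(v,e)|\ge W_j$. Also $|\omega(v,e)|\le W_{j+1}-1\le(1+\delta)W_j$, which proves (3). Let $w$ lie in the new set $\Omega_h$. Then $w$, $v$ and $e$ are vertices of $G$ in $A_h$, and $w\ne v,e$ because $|\omega(v,e)|\ge W_h$. So $w$ is adjacent to $v$ and $e$. The link retains all edges of $G$ between its vertices, and (1) follows. Property (2) holds because all added edges have $|\omega|<\Lambda$. Property (4) follows from the definition of $A'$, and (5) from the definition of the widths.
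\end{proof}

For a terminal position and $h\le j$, put $m=n-t\geq m_0$ and
\[
\Theta_h=\sum_{l=1}^t\log\frac{c_h(v_l)\,c_h(e_l)}{R_l}\;+\;m\log\frac{W_h^2}{2n\Lambda}.
\]
This quantity measures the volume that is available for Minkowski's theorem. Theorem~\ref{thm:R} follows from two propositions.

\begin{proposition}\label{prop:volume}
Every terminal position has an $h\le j$ with $\Theta_h\ge n/(200\lambda^2)$.
\end{proposition}

\begin{proposition}\label{prop:terminal}
Every terminal position satisfies $\eta(G)\ge n+d-t$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:R}]
Passing to a successor increases $t+j$ by one. By Lemma~\ref{lem:edges}, the inequality $\eta(G)\ge n+d-t$ holds in a non-terminal position if it holds in all its successors. By Proposition~\ref{prop:terminal} and downward induction on $t+j$, it holds in the initial position.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:volume}}
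Write $y_h=\log W_h$. Parts (3) and (5) of Lemma~\ref{lem:positions} give
\begin{equation}\label{eq:theta}
\Theta_h\ge\sum_{t_h<l\le t}\big(2y_h-y_{j(l)}\big)+m\log\frac{W_h^2}{2n\Lambda}-\delta n-Jk\log\Lambda.
\end{equation}
The last two terms are $o(n/\lambda^2)$ by \eqref{eq:errors}.

Suppose first that $j=J$. Then the position was created as a new stage, so $t_J=t$. For $h=J$ the sum in \eqref{eq:theta} is empty, and the next term is at least $m_0\log(n/2)=(\frac1{100}-o(1))\,n/\lambda^2$.

Now suppose that $t=n-m_0$. Choose $h\le j$ such that $(t-t_h)y_h^3$ is maximal, and put $u=t-t_h$. Since $t_{j(l)}\le l-1$, maximality gives $(t-l+1)y_{j(l)}^3\le uy_h^3$ for all $l$. Hence
\[
\sum_{t_h<l\le t}y_{j(l)}\le y_hu^{1/3}\sum_{x=1}^ux^{-1/3}\le\tfrac32uy_h.
\]
Comparison with $h=0$ gives $uy_h^3\ge t(\log2)^3$. The sum in \eqref{eq:theta} is therefore at least
\[
\tfrac12uy_h\ge\frac{t(\log2)^3}{2(\log\Lambda)^2}=\Big(\frac{(\log 2)^3}8-o(1)\Big)\frac n{\lambda^2}.
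\]
The next term is at least $-m_0\log(2n\Lambda)=-(\frac3{100}+o(1))\,n/\lambda^2$. As $(\log2)^3/8>\frac4{100}$, the proposition follows. \qed

\subsection{Proof of Proposition~\ref{prop:terminal}}
Fix $h$ as in Proposition~\ref{prop:volume} and put $W=W_h$. We apply Lemma~\ref{lem:vertices} to the set of vertices that lie in $A_h$. So fix a clique $\sigma$ of $G$ disjoint from $A_h$. We have to show that
\[
\eta(G_\sigma)\ge q_0:=n+d-t-|\sigma|,
\]
and we may assume that $q_0>0$. We will repeatedly turn a vertex into a cone point by adding edges in the order of their pairings. This is a version of the Euclidean algorithm in Maazen's connectivity proofs \cite{Maa}.

We construct, recursively in $q\le q_0$, induced subgraphs $H\subseteq G_\sigma$ together with systems $\cS$. The system consists of
\begin{itemize}
\item the \emph{old} lines $v_1,e_1,\dots,v_t,e_t$, with widths $c_h$;
\item the lines of $\sigma$, with width $2$;
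\item lines $f_1,u_1,\dots,f_q,u_q$, where $f_l$ has width $R'_l=|\omega(f_l,u_l)|\ge W$ and $u_l$ has width $W$.
\end{itemize}
They will satisfy the following two conditions.
\begin{enumerate}
\item[(a)] Every solution of $\cS$ is a vertex of $H$.
\item[(b)] Every vertex $w$ of $H$ has $|\omega(u_l,w)|\le\Lambda$ and $|\omega(f_l,w)|\le\max(R_l',\Lambda)$ for all $l\leq q$.
\end{enumerate}
For $q=0$ we take $H=G_\sigma$. Condition (a) follows from Lemma~\ref{lem:positions}(1), applied to $h$ and to $0$.

\begin{claim}\label{claim}
If $q<q_0$, then every system $\cS$ produced by the recursion has a solution.
\end{claim}

We first describe the recursion and finish the proof, assuming the claim. Let $q<q_0$, and choose a solution $f=f_{q+1}$ of $\cS$. If $|\cS|<2n$, we choose it orthogonal to all of $\cS$ and call it \emph{free}. Add to $H$ all missing edges $\{f,u\}$, in a well-order along which $|\omega(f,u)|$ does not decrease. The result is a cone. For each added edge we obtain a successor of $(H,\cS)$: its graph is the link of $\{f,u\}$ at the moment when it is added, and $u_{q+1}=u$.

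This link is an induced subgraph of $H$, since all added edges contain $f$. We have $R'_{q+1}\ge W$ by Lemma~\ref{lem:positions}(1). A solution $w$ of the enlarged system is thus a vertex of $H$ different from $f$ and $u$. It is adjacent to $u$ by Lemma~\ref{lem:positions}(1). Either it is adjacent to $f$ in $H$, or the edge $\{f,w\}$ was added before $\{f,u\}$. This proves (a), and (b) follows from Lemma~\ref{lem:positions}(2) and the choice of the order.

The inequality $\eta(H)\ge q_0-q$ is trivial for $q=q_0$. By Lemma~\ref{lem:edges} and downward induction, it holds for $q=0$, as required. \qed

\begin{proof}[Proof of Claim~\ref{claim}]
We have $|\cS|=2t+|\sigma|+2q\le2n+2d-|\sigma|$. By Lemma~\ref{lem:minkowski} we may assume that $|\cS|\ge2n$. Then $|\sigma|\le2d$, and the number of free lines is $\lceil m-|\sigma|/2\rceil$, which lies between $m-d$ and $m$. Let $B\subseteq\cS$ have $2n$ members, so that it omits at most $2d$. We estimate $\pf(\hat B)$ in three steps.

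By Lemma~\ref{lem:positions}(2) and (b), we have $|\omega(\hat s,\hat s')|\le\Lambda$ for all $s,s'\in\cS$. A free line $f_l$ is orthogonal to all earlier members of $\cS$ and to all other free lines. Every later member $s$, including $u_l$, has width at least $W$, so that
\begin{equation}\label{eq:free}
|\omega(\hat f_l,\hat s)|\le\frac{\max(R_l',\Lambda)}{R'_lW}\le\frac\Lambda{W^2}.
\end{equation}
The expansion of a Pfaffian along the row of a member $s$ reads
\[
\pf(\hat B)\le\sum_{s'\in B\setminus\{s\}}|\omega(\hat s,\hat s')|\;\pf\big(\hat B\setminus\{\hat s,\hat s'\}\big).
\]

\emph{Step 1: the free lines.} The family $B$ contains between $m-3d$ and $m$ free lines. Expand along each of them in turn. In a nonzero term, none of them is matched with an old line or with another free line. By \eqref{eq:free}, and since $2n\Lambda/W^2\ge1/n$, we get
\[
\pf(\hat B)\le(2n\Lambda/W^2)^m\,n^{3d}\,\max_{B'}\pf(\hat B').
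\]
Here $B'\subseteq B$ runs over subfamilies that have at most $2t+6d$ members, of which at least $2t-2d$ are old.

\emph{Step 2: the other lines that are not old.} Each $B'$ has at most $8d$ such lines. Expanding along them gives
\[
\pf(\hat B')\le(2n\Lambda)^{8d}\max_{B''}\pf(\hat B''),
\]
where $B''$ consists of old lines and omits at most $10d$ of them.

\emph{Step 3: the old lines.} By Lemma~\ref{lem:positions}(4), the Gram matrix of the vectors $\hat v_1,\dots,\hat v_t,\hat e_1,\dots,\hat e_t$ has the form
\[
\mathsf G=\begin{pmatrix}0&P\\-P^{\mathsf T}&Q\end{pmatrix},\qquad P=D(1+E).
\]
Here $D$ is diagonal with entries $\pm R_l/(c_h(v_l)c_h(e_l))$, and $E$ has nonzero entries only more than $k$ places below the diagonal. In particular $E^{\lceil n/k\rceil}=0$. The operator norms of $D^{-1}$, $E$ and $Q$ are at most $n^{O(1)}$. Summing the geometric series for $(1+E)^{-1}$, we find $\|P^{-1}\|\le n^{O(n/k)}$, and hence $\|\mathsf G^{-1}\|\le n^{O(n/k)}$.

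By Jacobi's formula for complementary minors, $\pf(\hat B'')^2$ is the product of $\det\mathsf G=(\det D)^2$ with a minor of $\mathsf G^{-1}$ of size at most $10d$. Therefore
\[
\pf(\hat B'')\le n^{O(dn/k)}\prod_{l=1}^t\frac{R_l}{c_h(v_l)\,c_h(e_l)}.
\]

The three steps together give $\pf(\hat B)\le\exp(-\Theta_h+O(dn\lambda/k))$. By Proposition~\ref{prop:volume} and \eqref{eq:errors}, it follows that $(2n)^{2d}\pf(M)\pf(\hat B)<1$ for large $n$. So Lemma~\ref{lem:minkowski} provides a solution.
\end{proof}

\section{Syzygies and vanishing}\label{sec:final}

In this last section we pass from $\cR$ to its subcomplex $\cP$, and from there to group homology. We prove the following two statements, for sufficiently large $n$ and with $\lambda=\log n$.

\begin{proposition}\label{prop:P}
Let $M$ have genus $n$ and $\log\pf(M)\le2n/\lambda^3$. Then $\eta(\cP(M))\ge n+\lfloor2n/\lambda^{10}\rfloor$. Consequently $H_p(K_\bullet(M))=0$ for $p<\lfloor2n/\lambda^{10}\rfloor$.
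\end{proposition}

\begin{proposition}\label{prop:vanishing}
Let $M$ have genus $n$ and $\log\pf(M)\le n/\lambda^3$. Then $H_i(\Gamma(M);\St(M))=0$ for $i\le n/\lambda^{10}$.
\end{proposition}

For $\pf(M)=1$, these give Theorem~\ref{thm:exact} and Theorem~\ref{thm:main}. Other lattices give congruence subgroups. For example, the pairing $\operatorname{diag}(\ell,1,\dots,1)$ between $M^+=\Z^n$ and $M^-=\Z^n$ has $\pf(M)=\ell$, and $\Gamma(M)\le\SL_n(\Z)$ is the stabilizer of the first basis vector modulo $\ell$.

\subsection{Proof of Proposition~\ref{prop:P}}
The second statement follows from the first by Lemma~\ref{lem:core}(2). Put $D=\lfloor2n/\lambda^{10}\rfloor$. For $0\le d\le D$, call a lattice $N$ of genus $g$ \emph{$d$-admissible} if
\[
n-2(D-d)\le g\le n\qquad\text{and}\qquad\pf(N)\le n^{D-d}\pf(M).
\]
We show by induction on $d$ that $\eta(\cP(N))\ge g+d$ for all such $N$. This suffices, as $M$ is $D$-admissible. The case $d=0$ is Lemma~\ref{lem:core}(1), so let $d\ge1$.

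For complexes $\cX,\cX'$ of lines, let $\cX\perp\cX'$ be the subcomplex of their join that consists of the simplices $(S,S')$ with $S$ orthogonal to $S'$. If $\cX$ is $\cP(N')$ or $\cR(N')$, for a possibly degenerate $N'$, then
\begin{equation}\label{eq:retract}
\cI(N')\perp\cX\simeq\cX.
\end{equation}
Indeed, the retraction $(I,S)\mapsto(\emptyset,I\cup S)$ is contiguous to the identity, because $(I,I\cup S)$ is a simplex. We now filter
\[
Z=\cP(N)\perp\cR(N)
\]
in two ways, as in the proof of Lemma~\ref{lem:core}.

First filter by the size of the core of the first component. A core $C$ with $p$ pairs contributes the augmented chain complex of $\cI(C^\perp)\perp\cR(C^\perp)\simeq\cR(C^\perp)$, shifted up by $2p$. We claim that $2p+\eta(\cR(C^\perp))\ge g+d$. For $p\ge d$ this follows from Lemma~\ref{lem:core}(1). For $p<d$, the lattice $C^\perp$ has genus between $n-3D$ and $n$, and $\log\pf(C^\perp)\le2n/\lambda^3+D\lambda$. So Theorem~\ref{thm:R} applies for large $n$ and gives $\eta(\cR(C^\perp))\ge g-p+d$. We conclude that $\eta(Z)\ge g+d$.

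Next filter by the size of the core of the second component. Let $Z'\subseteq Z$ be the subcomplex where this core has at most two elements. By \eqref{eq:retract}, a core $C$ with $|C|\ge3$ contributes the reduced homology of $\cP(C^\perp)$, shifted up by $|C|$. This is zero if $C^\perp$ is degenerate. Otherwise let $g-r$ be the genus of $C^\perp$, and put $x=|C|-r-1$. From $2r\le|C|$ and $|C|\ge3$ we get $x\ge1$ and $r\le x+1\le2x$. We claim that
\[
\eta(\cP(C^\perp))\ge g-r+d-x.
\]
For $x\ge d$ this is Lemma~\ref{lem:core}(1). For $x<d$, Lemma~\ref{lem:perp} gives $\pf(C^\perp)\le(4x)^x\pf(N)\le n^x\pf(N)$. So $C^\perp$ is $(d-x)$-admissible, and the induction hypothesis applies.

Adding the shift $|C|=r+x+1$, we see that $H_j(Z,Z')=0$ for $j\le g+d-1$. Hence $\eta(Z')\ge g+d$. Finally, a core with two elements is a hyperbolic pair. Therefore $(S,S')\mapsto S\cup S'$ is a simplicial retraction of $Z'$ onto $\cP(N)$, and $\eta(\cP(N))\ge g+d$. \qed

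\subsection{Proof of Proposition~\ref{prop:vanishing}}
We show that a stabilization map is both surjective and zero, a strategy that goes back to \cite{APS,MNP}. Put $I=\lfloor n/\lambda^{10}\rfloor$. We prove by induction on $i\le I$ that $H_i(\Gamma(N);\St(N))=0$ for all lattices $N$ with $\pf(N)=\pf(M)$ and of genus $g$ with $n-3(I-i)\le g\le n$.

Fix such an $N$, and let $N'$ have genus $g$ or $g-1$ and the same Pfaffian. For large $n$, Proposition~\ref{prop:P} shows that $K_\bullet(N')$ is exact in degrees at most $i$. The $\Gamma(N')$-module $K_p(N')$ is a sum of modules induced from the stabilizers $\Gamma_C$ of cores $C$. By Lemma~\ref{lem:perp}, $\Gamma(C^\perp)$ is a normal subgroup of $\Gamma_C$, and it acts trivially on $\ori(C)$.

Let $2\le p\le i+1$. Then $C^\perp$ has genus at least $g-1-p\ge g-3(p-1)$. By induction, $H_q(\Gamma(C^\perp);\St(C^\perp))=0$ for all $q\le i-p+1$. The Hochschild--Serre spectral sequence and Shapiro's lemma give $H_{i-p+1}(\Gamma(N');K_p(N'))=0$. By dimension shifting, the map
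\[
H_i(\Gamma(N');K_1(N'))\to H_i(\Gamma(N');\St(N'))
\]
is surjective.

For $p=1$, the induction hypothesis gives $H_q(\Gamma(C^\perp);\St(C^\perp))=0$ for $q<i$. Hence $H_i(\Gamma(C^\perp);\St(C^\perp))$ surjects onto $H_i(\Gamma_C;\ori(C)\otimes\St(C^\perp))$. It follows that $H_i(\Gamma(N');\St(N'))$ is generated by the images of the groups $H_i(\Gamma(C^\perp);\St(C^\perp))$ under multiplication by $[w]-[v]$, where $C=\{v,w\}$ runs over the hyperbolic pairs.

Apply this once in the symplectic setting and twice in the linear setting, starting with $N'=N$. We find that $H_i(\Gamma(N);\St(N))$ is generated by the images of cross products
\[
H_0(\Gamma(L);\St(L))\otimes H_i(\Gamma(L^\perp);\St(L^\perp))\to H_i(\Gamma(N);\St(N)),
\]
where $L$ is a unimodular summand of genus one, respectively two. In both settings $\Gamma(L)=\SL_2(\Z)$, and $\St(L)$ is the group of divisors of degree zero on $\mathbb P^1(\Q)$. This group is generated by the oriented edges of the Farey graph, which form a single orbit. Their common class $z$ in the coinvariants satisfies $2z=0$, by reversing an edge, and $3z=0$, by going around a triangle. So $H_0(\Gamma(L);\St(L))=0$, which completes the induction. \qed

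\subsection{Proof of Corollary~\ref{cor:rognes}}
We work in the linear setting with unimodular lattices, and identify such a lattice with the free abelian group $M^+$. The Steinberg modules form a graded-commutative monoid $\St$ for the convolution product $(X\otimes Y)(U)=\bigoplus_{U=U'\oplus U''}X(U')\otimes Y(U'')$, see \cite{MNP}. Its $\Tor$ groups are defined by the bar construction.

The group $\tilde H_{n+p-3}(\CB_n(\Z))$ is a direct summand of the rank $n$ part of $\Tor_p^{\St}(\Z,\Z)$. This rests on work of Miller--Patzt--Wilson \cite{MPW}; see \cite[Theorem 2.8 and Propositions 2.9, 2.10, 3.2]{BMP}. It thus suffices to show that $\Tor_p^{\St}(\Z,\Z)$ vanishes in ranks above $\rho(p)=C_0\,p\,(\log(p+2))^{10}$, for some constant $C_0\geq 1$. By Theorem~\ref{thm:exact}, we can choose $C_0$ such that $H_q(K_\bullet)$ vanishes in ranks above $\rho(q)$ for all $q\ge1$.

The complex $K_\bullet$ consists of $\St$-modules $K_p=\St\otimes F_p$, where $F_p$ is concentrated in rank $p$. So there is a spectral sequence
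\[
E^2_{p,q}=\Tor_p^{\St}(\Z,H_q(K_\bullet))\Longrightarrow F_{p+q}.
\]
By Ash--Rudolph \cite{AR}, the monoid $\St$ is generated in rank one. Hence $H_0(K_\bullet)=\Z$, in rank zero. Multiplication by a generator of rank one is null-homotopic on $K_\bullet$, by adjoining the corresponding pair to $C$. So the elements of positive rank act trivially on every $H_q(K_\bullet)$.

We now argue by induction on $p$. The universal coefficient theorem shows that for $q\ge1$, the group $E^2_{p-q-1,q}$ vanishes in ranks above $\rho(p-q-1)+\rho(q)\le\rho(p)$. In ranks above $\rho(p)\geq p$ we therefore have $\Tor_p^{\St}(\Z,\Z)=E^2_{p,0}=E^\infty_{p,0}=0$. \qed

\end{document}
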